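\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\newtheorem{thr}{Theorem}
\newtheorem{claim}[thr]{Claim}
\theoremstyle{definition}
\newtheorem{problem}[thr]{Problem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Rank}{\operatorname{Rank}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title{Nonnegative rank depends on the field exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct integer matrices which are sums of $r$ nonnegative rank-one matrices but require at least $2^{r^c}$ such summands over the rationals, where $c>0$ is an absolute constant. Since $r2^r$ rational summands always suffice, this determines the size of the gap in the problem of Cohen and Rothblum up to a power in the exponent.
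\end{abstract}

\maketitle

For a subfield $\mathcal{F}\subset\R$ and a nonnegative matrix $A$ over it, write $\Rank_+(A,\mathcal{F})$ for the least number of nonnegative rank-one matrices over $\mathcal{F}$ that add up to $A$, and put $\Rank_+A=\Rank_+(A,\R)$. Cohen and Rothblum~\cite{CR} asked whether $\Rank_+(A,\Q)$ can differ from $\Rank_+A$. It can, and we study the quantitative form of their question.

\begin{problem}\label{pr}
Is $\Rank_+(A,\Q)$ bounded by a polynomial in $\Rank_+A$, for all nonnegative rational matrices $A$?
\end{problem}

Nonnegative rank measures the size of linear extended formulations~\cite{Yan}, so the problem asks how much a linear program can gain from irrational coefficients. The two ranks agree if $\Rank_+A\leqslant3$, see~\cite{KRS}. Shitov~\cite{Sh2} separated them by a matrix with real nonnegative rank at most $19$ and rational nonnegative rank at least $20$. Independently, Chistikov, Kiefer, Maru\v{s}i\'c, Shirmohammadi and Worrell~\cite{CKMSW} found a matrix with ranks $5$ and $6$. Shitov's universality theorem~\cite{Sh3} shows that an optimal factorization may require any prescribed real algebraic number, but the gap it guarantees is again one. Block-diagonal sums make the difference of the ranks large and leave their ratio unchanged. We know of no earlier examples with an unbounded ratio.

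\bigskip

We answer Problem~\ref{pr} in the negative.

\begin{thr}\label{main}
There is a constant $c>0$ such that, for every sufficiently large $r$, some nonnegative integer matrix $\mathcal{A}$ has $\Rank_+\mathcal{A}\leqslant r$ and $\Rank_+(\mathcal{A},\Q)\geqslant2^{r^c}$.
\end{thr}

The following elementary bounds show that the gap cannot be more than exponential. They also show that every factorization of $\mathcal{A}$ with $r$ summands over a number field needs a field of degree at least $2^{r^c}/r$.

\begin{claim}\label{upper}
Let $A$ be a nonnegative rational matrix, let $r=\Rank_+A$, and let $\mathcal{F}\subset\R$ be a number field. Then
$$\Rank_+(A,\Q)\leqslant r2^r\quad\text{and}\quad\Rank_+(A,\Q)\leqslant[\mathcal{F}:\Q]\Rank_+(A,\mathcal{F}).$$
\end{claim}

\begin{proof}
A rational linear system with a nonnegative solution has a nonnegative rational solution. So it suffices to put the columns of $A$ in a real cone generated by the stated number of nonnegative rational vectors.

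Let $A=WH$ be an optimal real factorization, and let $L$ be the column space of $A$. The cone $\{h\geqslant0:Wh\in L\}$ has at most $2^r$ extreme rays, since they are determined by their supports. By Carath\'eodory's theorem, the image of each of them under $W$ lies in a cone generated by at most $r$ extreme rays of the rational cone $\{v\in L:v\geqslant0\}$. This gives the first bound.

Now let $A=WH$ be optimal over $\mathcal{F}$. The nonzero entries of $W$ lie in the open half-space of $\mathcal{F}\otimes\R$ on which the embedding $\mathcal{F}\subset\R$ is positive. Enclose them in the interior of a simplicial cone with generators in this half-space, and perturb the generators to elements $\omega_j\in\mathcal{F}$. Then $\omega_j>0$ and $W=\sum\omega_jW_j$ with nonnegative rational $W_j$. The columns of the $W_j$ give the second bound.
\end{proof}

Our constant $c$ is small, and we do not know whether $2^{\Omega(r)}$ can be attained. Nor do we claim that $\mathcal{A}$ is the slack matrix of a polytope.

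As in~\cite{Sh2,Sh3}, we encode a problem about unknown entries in a matrix with known entries. The encoding is different, because it has to withstand exponentially many additional summands. Claims~\ref{equiv}--\ref{system} produce a system of linear equations on unknown matrices which has a real solution of rank one and no rational solution of small rank. Claims~\ref{real}--\ref{rational} turn this system into $\mathcal{A}$.

Throughout, $\ell$ is a large integer, $p_1,\ldots,p_\ell$ are the first $\ell$ primes, and the constants in $O(\cdot)$ are absolute. We view $\Gamma=\{0,1\}^\ell$ as a group under addition modulo $2$, and we put $\theta(a)=\prod_jp_j^{a_j/2}$ for $a\in\Gamma$. Note that $\theta(a)\theta(b)^{\pm1}\in\theta(a+b)\Q$.

\bigskip

We begin with approximate representations. All representations are complex and finite-dimensional. Two linear maps are \textit{$e$-close} if their difference has rank at most $e$. A function $f$ on a lattice of subspaces is \textit{submodular} if
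$$f(L+L')+f(L\cap L')\leqslant f(L)+f(L');$$
an example is $\dim\varphi(L)$ for a linear map $\varphi$. A sum of two minimizers of such an $f$ is a minimizer. So if $f$ takes finitely many values, it has a largest minimizer, and this minimizer is fixed by every symmetry of $f$.

The next claim is a version for finite groups of a lemma of Kazhdan and Polishchuk~\cite[Lemma~2.1]{KP}, who follow Wagner. We need a linear bound, so we include a proof.

\begin{claim}\label{equiv}
Let $\pi,\pi'$ be representations of a finite group $G$ on $U,U'$. If $\varphi:U\to U'$ is linear and $\pi'(g)\varphi$ is $e$-close to $\varphi\pi(g)$ for all $g$, then $\varphi$ is $2e$-close to an equivariant map.
\end{claim}

\begin{proof}
Let $W\subset U\oplus U'$ be the graph of $\varphi$, and put $\delta(L,W)=2\dim(L+W)-\dim L-\dim W$. The average of $\delta(L,gW)$ over $g\in G$ is submodular in $L$ and is at most $2e$ at $L=W$. Its largest minimizer $L$ is invariant, so $\delta(L,W)\leqslant2e$.

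Let $L_1$ be an invariant complement of $L\cap U'$ in $L$. Since $W\cap U'=0$, the codimension of $L_1$ in $L$ is at most $\dim L-\dim(L\cap W)$. Hence $\dim(L_1\cap W)\geqslant\dim W-\delta(L,W)$. The space $L_1$ is the graph of an equivariant map on an invariant subspace of $U$, and we extend this map by zero on an invariant complement.
\end{proof}

\begin{claim}\label{merge}
Let $\alpha,\beta$ be representations of finite abelian groups $G,H$ on $V$. If $\alpha(g)\beta(h)$ is $e$-close to $\beta(h)\alpha(g)$ for all $g,h$, then there is a representation $\pi$ of $G\times H$ on $V$ with $\pi(g,h)$ being $O(e)$-close to $\alpha(g)\beta(h)$ for all $g,h$.
\end{claim}

\begin{proof}
Put $R=\dim V$. Extend $\beta$ to the group algebra $E=\C[H]$, and let $\mathcal{C}$ be the commutant of $\alpha(G)$. By Claim~\ref{equiv}, each $\alpha(g)$ is $2e$-close to an operator commuting with $\beta(E)$. So its commutator with any $\beta(b)$, $b\in E$, has rank at most $4e$. By Claim~\ref{equiv} again, $\beta(b)$ is $8e$-close to an element of $\mathcal{C}$.

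Thus $E$ is covered by the projections of the varieties
$$\{(b,c)\in E\times\mathcal{C}:\Rank(\beta(b)-c)=j\},\qquad j\leqslant8e.$$
One of these projections is dominant. By generic smoothness, the tangent space of that variety at some point $(b_0,c_0)$ projects onto $E$. Let $V_0$ and $V_1$ be the kernel and the image of $\beta(b_0)-c_0$. A tangent vector to the manifold of rank-$j$ operators at this operator maps $V_0$ into $V_1$. So there is a \textit{linear} map $\gamma:E\to\mathcal{C}$ with
$$\gamma(1)=\mathrm{id},\qquad(\beta(b)-\gamma(b))V_0\subset V_1\ \text{ for all }b\in E,$$
and $\codim V_0=\dim V_1\leqslant8e$.

Let $H$ act on the first factor of $E\otimes V$, and let $G$ act on the second. The map $\varphi(b\otimes v)=\gamma(b)v$ is $G$-equivariant, and the map $\psi(b\otimes v)=\beta(b)v$ is $H$-equivariant. They agree modulo $V_1$ on $E\otimes V_0$. Consider the lattice of pairs $(V',N)$, where $V'\subset V$ is a subspace and $N\subset E\otimes V'$ is an $H$-invariant subspace. The function
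$$f(V',N)=\dim\bigl((E\otimes V')/N\bigr)+2\dim\varphi(N)+2\codim V'$$
is submodular and $G$-invariant. It is at most $R+32e$ for $V'=V_0$ and $N=\ker\psi\cap(E\otimes V_0)$.

Let $(V',N)$ be the largest minimizer. It is $G$-invariant, so $G\times H$ acts on $U=(E\otimes V')/N$. Put $\Delta=\dim\varphi(N)+\codim V'$. Since $\gamma(1)=\mathrm{id}$, the induced map $U\to V/\varphi(N)$ has rank at least $R-\Delta$. Together with $\dim U+2\Delta\leqslant R+32e$, this gives $\Delta\leqslant32e$ and $\dim U=R+O(e)$.

Lift the induced map to $\Phi:U\to V$. Its kernel and cokernel have dimension $O(e)$, and $\Phi g-\alpha(g)\Phi$ has image in $\varphi(N)$. The image $U_0$ of $E\otimes(V'\cap V_0)$ in $U$ has dimension at least $\dim(V'\cap V_0)-\dim\varphi(N)$, so it has codimension $O(e)$. Also $\Phi h-\beta(h)\Phi$ maps $U_0$ into $V_2+\beta(h)V_2$, where $V_2=V_1+\varphi(N)$. So $\Phi$ intertwines both actions up to rank $O(e)$. Add or delete $O(e)$ one-dimensional summands of $U$ to make its dimension $R$. Then change $\Phi$ by a map of rank $O(e)$ to make it invertible, and transport the action to $V$.
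\end{proof}

Elek and Grabowski~\cite{EG} proved that unitary or self-adjoint matrices which almost commute in the rank metric are close to commuting ones. We cannot assume unitarity, and we need a loss polynomial in $\ell$.

\begin{claim}\label{stab}
There is an absolute constant $K$ with the following property. Suppose $t:\Gamma\to\GL_R(\C)$ is such that $t(a)t(b)$ is $e$-close to $t(a+b)$ for all $a,b$.

(1) There is a representation $\pi$ of $\Gamma$ with $\pi(a)$ being $K\ell^Ke$-close to $t(a)$ for all $a$.

(2) If $t(a)\in\theta(a)\GL_R(\Q)$ for all $a$, and $8K\ell^Ke\leqslant R$, then $R\geqslant2^{\ell-1}$.
\end{claim}

\begin{proof}
We prove (1) for all $\ell\geqslant1$. If $\ell=1$, then $t(0)$ is $e$-close to the identity, and $t(1)^2-1$ has rank at most $2e$. Let $\pi(1)$ equal $t(1)$ on the kernel of $t(1)^2-1$ and the identity on a complement. If $\ell>1$, split $\Gamma$ into two factors of dimension at most $\lceil\ell/2\rceil$. Correct $t$ on each factor by induction and apply Claim~\ref{merge}. The loss is multiplied by an absolute constant at each of the $\lceil\log_2\ell\rceil$ levels, which proves (1).

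For (2), let $\chi$ be a character of $\Gamma$. Some automorphism $\sigma$ of $\C$ sends $\theta(a)$ to $\chi(a)\theta(a)$ for all $a$, so $\sigma(t(a))=\chi(a)t(a)$. Hence $\sigma(\pi(a))$ is $R/4$-close to $\chi(a)\pi(a)$. Claim~\ref{equiv}, applied to the identity map, gives an equivariant map of rank at least $R/2$ between these two representations. The characters of $\Gamma$ take the values $\pm1$, so $\sigma(\pi)$ is isomorphic to $\pi$. If $\mu(\psi)$ is the multiplicity of a character $\psi$ in $\pi$, we get
$$\sum\nolimits_\psi\min\{\mu(\psi),\mu(\chi\psi)\}\geqslant R/2.$$
At most $R$ multiplicities are nonzero, so the average of the left side over $\chi$ is at most $R^2/2^\ell$.
\end{proof}

\bigskip

The next claim says that a well-spread family of vectors stays nearly spanning when we condition on one of many independent variables. It is in the spirit of Nayak's bound for random access codes~\cite{Nay}, and the scaling is that of Barthe and Forster~\cite{Bar,For}. We use the matrix Hoeffding inequality~\cite[Theorem~1.3]{Tro}: if $Y_1,\ldots,Y_n$ are independent symmetric $R\times R$ matrices with mean zero and norm at most one, then $\sum Y_j$ has an eigenvalue at least $\eta n$ with probability at most $R\exp(-n\eta^2/8)$.

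\begin{claim}\label{slice}
Let $w$ be a random vector in $\R^R$ on a finite probability space, and assume that $\codim W\leqslant\lambda\Pr(w\notin W)$ for every subspace $W$. Let $\xi_1,\ldots,\xi_n$ be independent random variables on the same space. Let $W_j$ be the span of the values that $w$ can take given the value of $\xi_j$. Then, for every $\eta>0$,
$$\frac1n\sum\nolimits_j\E\codim W_j\leqslant\eta R+2\lambda R\exp(-n\eta^2/8).$$
\end{claim}

\begin{proof}
By compactness of the Grassmannians, there is $\varepsilon>0$ such that, for every $W$, the distance from $w$ to $W$ is at least $\varepsilon$ with probability at least $\codim W/\lambda$. Let $T\in\GL_R(\R)$ have singular values $t_1\geqslant\ldots\geqslant t_R$. Taking $W$ to be the span of the last $R-i$ right singular vectors, we get $\Pr(|Tw|\geqslant\varepsilon t_i)\geqslant i/\lambda$. Therefore
$$2\lambda\,\E\log(1+|Tw|^2)-\log\det(T^\top T)\geqslant\sum\nolimits_i\bigl(2\log(1+\varepsilon^2t_i^2)-\log t_i^2\bigr).$$
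The right side tends to infinity when some $t_i$ tends to $0$ or $\infty$, so the left side attains its minimum. After a change of coordinates, it does so at $T=I$. Differentiating, we get $2\lambda\,\E\,vv^\top=I$, where $v=w/\sqrt{1+|w|^2}$.

Let $\Pi_j$ be the orthogonal projector onto $W_j^\perp$, and put $M=\frac1n\sum\E\,\Pi_j$. Since $\Pi_jv=0$, we have $v^\top Mv=\frac1n\sum v^\top(\E\,\Pi_j-\Pi_j)v$. This is at most $\eta|v|^2$ outside an event of probability $R\exp(-n\eta^2/8)$, and it is always at most one. The claim follows from $\operatorname{tr}M=2\lambda\,\E\,v^\top Mv$ and $2\lambda\,\E|v|^2=R$.
\end{proof}

\begin{claim}\label{glue}
There is $k=\ell^{O(1)}$ with the following property. Let $G_1,\ldots,G_k$ be rational matrices with rows and columns indexed by $X=\Gamma^k$ and with no zeros on the diagonal. Put $\widehat G_s(x,y)=G_s(x,y)\theta(y_s)/\theta(x_s)$, and assume that
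\begin{equation}\label{agree}
\widehat G_s(x,y)=\widehat G_{s'}(x,y)\quad\text{whenever}\quad x_s+x_{s'}=y_s+y_{s'}.
\end{equation}
Then some $G_s$ has rank at least $2^{\ell-1}$.
\end{claim}

\begin{proof}
Let $\eta$ be a sufficiently small absolute constant times $\ell^{-K}$. Take $k=2n+1=\ell^{O(1)}$ so that $2\lambda\exp(-n\eta^2/8)\leqslant\eta$, where $\lambda=k2^\ell$. Suppose that all the ranks are less than $2^{\ell-1}$. Give $X$ the uniform distribution, and choose $P\subset X$ minimizing
$$\sum\nolimits_s\Rank G_s(P|P)+\lambda\Pr(X\setminus P),$$
where $G_s(P|P)$ is the principal submatrix on $P$. Comparison with $X$ shows that $P$ is nonempty, so $R_s=\Rank G_s(P|P)\geqslant1$.

Write $G_s(x,y)=\langle w_s(x),h_s(y)\rangle$ for $x,y\in P$, with vectors in $\Q^{R_s}$, and let $w_s,h_s$ vanish outside $P$. Deleting from $P$ all $x$ with $w_s(x)\notin W$ brings the $s$th rank down to at most $\dim W$ and increases no other rank. By minimality, $w_s$ satisfies the hypothesis of Claim~\ref{slice}, and so does $h_s$.

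A \textit{cell} of a triple of distinct indexes $s,s',s''$ is a subset of $X$ obtained by fixing $x_s+x_{s'}$ and $x_s+x_{s''}$. The partition into cells does not depend on the order of the triple. For a cell $D$, let $e_s(D)$ be the sum of the codimensions of the spans of $w_s(D)$ and $h_s(D)$. If we fix $s$ and split the other indexes into $n$ pairs $\{s',s''\}$, then the $n$ variables $(x_s+x_{s'},x_s+x_{s''})$ are independent. By Claim~\ref{slice}, the average of $e_s(D)/R_s$ over all triples containing $s$ and all their cells is at most $4\eta$. So some triple, say $1,2,3$, has $\sum_{s\leqslant3}\E\,e_s(D)/R_s\leqslant12\eta$.

Put $R=\max\{R_1,R_2,R_3\}$ and $e(D)=2\sum_{s\leqslant3}e_s(D)$, so that $\E\,e(D)\leqslant24\eta R$. By~\eqref{agree}, the matrices $G_1,G_2,G_3$ have equal ranks on $D\cap P$. This common rank lies between $R_s-e_s(D)$ and $R_s$ for each $s\leqslant3$. Hence, after padding all vectors with zeros to length $R$, each of the six spans has codimension at most $e(D)$.

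Fix $s<s'\leqslant3$ and $a\in\Gamma$. Put $P_a=\{x\in P:x_s+x_{s'}=a\}$, and let $\varepsilon$ be the least $e(D)$ over the cells on which $x_s+x_{s'}=a$. Write $\widehat w_s(x)=w_s(x)/\theta(x_s)$. Choose a maximal linearly independent family of vectors $\widehat w_s(x)$ with $x\in P_a$. Let $T$ send them to the corresponding $\widehat w_{s'}(x)$ and vanish on a rational complement of their span. The entries of $T$ lie in $\theta(a)\Q$.

By~\eqref{agree}, the differences $\widehat w_{s'}(x)-T\widehat w_s(x)$ with $x\in P_a$ are orthogonal to $h_{s'}(P_a)$. So they span a space of dimension at most $\varepsilon$, and $\Rank T\geqslant R-2\varepsilon$. Thus $T$ is $2\varepsilon$-close to some $T^{ss'}_a\in\theta(a)\GL_R(\Q)$, for which the differences span a space of dimension at most $3\varepsilon$.

Write $A_a,B_a,C_a$ for $T^{12}_a,T^{23}_a,T^{13}_a$. Let $D_{ab}$ be the cell with $x_1+x_2=a$ and $x_2+x_3=b$. The matrix $B_bA_a-C_{a+b}$ maps the span of $w_1(D_{ab})$ into a space of dimension at most $9e(D_{ab})$. Hence
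$$\E_{a,b}\Rank(B_bA_a-C_{a+b})\leqslant240\eta R.$$

We finish by self-correction, as in~\cite{BLR}. Fix $g\in\Gamma$. Comparing both $B_bA_{a+g}$ and $B_{b+g}A_a$ with $C_{a+b+g}$, we see that $A_{a+g}A_a^{-1}-B_b^{-1}B_{b+g}$ has average rank $O(\eta R)$. By the triangle inequality, one of the matrices $A_{a'+g}A_{a'}^{-1}$, which we call $t(g)$, satisfies
$$\E_a\Rank\bigl(t(g)-A_{a+g}A_a^{-1}\bigr)=O(\eta R).$$
Averaging the identity $A_{a+g+h}A_a^{-1}=(A_{a+g+h}A_{a+h}^{-1})(A_{a+h}A_a^{-1})$ over $a$ shows that $t(g)t(h)$ is $O(\eta R)$-close to $t(g+h)$ for all $g,h$. Since $t(g)\in\theta(g)\GL_R(\Q)$, Claim~\ref{stab} gives $R\geqslant2^{\ell-1}$, a contradiction.
\end{proof}

A \textit{rectangle} is a set $X'\times X''$ with $X',X''\subset X$. We now express~\eqref{agree} by a short list of equations, each imposed on a rectangle.

\begin{claim}\label{system}
There is a system of $\ell^{O(1)}$ equations
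\begin{equation}\label{sys}
\sum\nolimits_{i=1}^nB_{\tau i}\,G_i(x,y)=b_\tau\quad\text{for all }(x,y)\in\mathcal{R}_\tau
\end{equation}
in $n=\ell^{O(1)}$ unknown $X\times X$ matrices, with rectangles $\mathcal{R}_\tau$ and integer coefficients of size $\ell^{O(1)}$, which has a real solution consisting of rank-one matrices, while every rational solution contains a matrix of rank at least $2^{\ell-1}$.
\end{claim}

\begin{proof}
Put $x_0=y_0=0$, and let $G_0$ be the all-ones matrix. For $0\leqslant s<s'\leqslant k$, join $G_s$ to $G_{s'}$ by a chain $G_s=H_0,H_1,\ldots,H_\ell=G_{s'}$ whose inner terms are new unknowns. For each $j\geqslant1$ and each choice of the four bits $x_{sj},x_{s'j},y_{sj},y_{s'j}$ with an even sum, impose the equation
$$H_j=p_j^{\,\varepsilon}H_{j-1},\qquad\text{where }2\varepsilon=x_{s'j}-x_{sj}-y_{s'j}+y_{sj},$$
on the rectangle defined by these bits, and clear the denominator.

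A real solution is $H_j(x,y)=\theta(x^j)/\theta(y^j)$, where $x^j$ takes its first $j$ bits from $x_{s'}$ and the others from $x_s$, and likewise for $y^j$. If $x_s+x_{s'}=y_s+y_{s'}$, then the ratio of any solution to this one is constant along the chain. This gives~\eqref{agree}, and the case $s=0$, $x=y$ gives $G_{s'}(x,x)=1$. So Claim~\ref{glue} applies.
\end{proof}

\bigskip

We are ready to define the matrix $\mathcal{A}$. Along with each equation $\tau$ of~\eqref{sys}, we list its negative $-\tau$, with the same rectangle. We call $\tau$ \textit{active} at $(x,y)$ if $(x,y)\in\mathcal{R}_\tau$. Fix an integer $q=\ell^{O(1)}$ which is at least $k\ell$, $n$, the number of equations, and every $|B_{\tau i}|$. Note that $|X|\leqslant2^q$. Put $N=q^5$ and $d=3q^2$.

For each unknown $G_i$, take a \textit{pool} consisting of a left side and a right side. Each side contains $4q$ numbered \textit{blocks} of $N$ \textit{permanent ports}. For each equation $\tau$, take $N$ \textit{switches} of type $\tau$. Every such switch owns $|B_{\tau i}|$ further ports in the $i$th pool. They are on the left if $B_{\tau i}>0$ and on the right if $B_{\tau i}<0$. Each side has fewer than $q^8$ ports, which we number starting from one.

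A \textit{configuration} is a string $z\in\Sigma^\kappa$ of digits from $\Sigma=\{0,\ldots,q-1\}$, with one digit for each switch and eight digits for each port. A switch is \textit{on} if its digit is nonzero. A port \textit{names} the port on the opposite side of its pool whose number is given by its eight digits, if there is such a port. A port is \textit{live} if it is permanent or its switch is on. Two live ports that name each other are \textit{matched}, and all other live ports are \textit{loose}.

Let $c_\tau(z)$ count the switches of type $\tau$ that are on. Let $f_i^+(z)$ and $f_i^-(z)$ count the loose ports on the left and on the right of the $i$th pool. Matched ports come in pairs, so
\begin{equation}\label{balance}
f_i^+(z)-f_i^-(z)=\sum\nolimits_\tau B_{\tau i}\,c_\tau(z)\quad\text{for every }z.
\end{equation}
Let $I_\tau$ be the indicator of the complement of $\mathcal{R}_\tau$. For a sufficiently large integer $C$, put
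$$\mathcal{P}_{xy}(z)=C\sum\nolimits_i\bigl(f_i^+(z)+f_i^-(z)\bigr)+\sum\nolimits_\tau\bigl(b_\tau+CI_\tau(x,y)\bigr)c_\tau(z).$$

Finally, we compose with the index function, as in~\cite{RM}. Put $m=\kappa^4$; note that $q^5\leqslant\kappa=\ell^{O(1)}$. For a \textit{pointer} $u\in\{1,\ldots,m\}^\kappa$ and a \textit{table} $Z\in\Sigma^{\kappa\times m}$, let $Z[u]$ be the configuration $(Z_{1u_1},\ldots,Z_{\kappa u_\kappa})$. The rows of $\mathcal{A}$ are the pairs $(x,u)$, its columns are the pairs $(y,Z)$, and its entries are the integers $\mathcal{P}_{xy}(Z[u])$.

\begin{claim}\label{real}
The matrix $\mathcal{A}$ is nonnegative, and $\Rank_+\mathcal{A}\leqslant\ell^{O(1)}$. Moreover, $\mathcal{P}_{xy}(z)=0$ if $z$ has no loose ports and all switches that are on have types active at $(x,y)$.
\end{claim}

\begin{proof}
Let $(G_i)$ be the real solution from Claim~\ref{system}. By~\eqref{sys} and~\eqref{balance},
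$$\mathcal{P}_{xy}=\sum_i\bigl((C+G_i)f_i^++(C-G_i)f_i^-\bigr)+\sum_\tau I_\tau\Bigl(C+b_\tau-\sum_iB_{\tau i}G_i\Bigr)c_\tau,$$
where $G_i$ and $I_\tau$ are evaluated at $(x,y)$. This proves the last assertion.

The identity $2(M^2+ab)=(M+a)(M+b)+(M-a)(M-b)$ shows that adding a large constant to all entries of a real matrix of rank $j$ gives a matrix of nonnegative rank at most $2j+1$. Also $\Rank_+I_\tau\leqslant2$, and nonnegative rank is submultiplicative under entrywise products. So every coefficient above is a matrix of nonnegative rank $O(q)$.

Once the eight digits of a port are fixed, whether it is loose depends on at most ten other digits. Hence $f_i^\pm$ and $c_\tau$ are sums of $\ell^{O(1)}$ nonnegative functions of at most $18$ digits each. Such a function of $Z[u]$ is a matrix of nonnegative rank at most $m^{18}$, as one sees by splitting the rows according to the relevant coordinates of $u$.
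\end{proof}

A function on $\Sigma^\kappa$ has \textit{low degree} if it is a sum of functions each depending on at most $d$ digits. The next claim replaces arbitrary summands of $\mathcal{A}$ by functions of low degree. Its first half follows the use of spread families in lifting theorems~\cite{LMMPZ}. Its second half is a dimension count in the manner of Smolensky~\cite{Smo}; compare the rank arguments of Pitassi and Robere~\cite{PR}.

We use Janson's inequality~\cite[Theorem~2.14]{JLR} in the following form. Consider events each stating that all indicators in a given set equal one, where the indicators are independent. Then none of the events occurs with probability at most $\exp(-\mu^2/(2\Delta))$. Here $\mu$ is the sum of their probabilities, and $\Delta$ is the sum of the probabilities of intersections over all ordered pairs of events, equal or not, whose sets meet.

\begin{claim}\label{lift}
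Let $\rho=\Rank_+(\mathcal{A},\Q)\leqslant2^q$. Then, for $1\leqslant\nu\leqslant\rho$ and $x,y\in X$, there are rational numbers $w_\nu(x)$, sets $S_\nu(x)$ of at most $3q$ digit positions, and functions $F_{\nu y}:\Sigma^\kappa\to\Q$ of low degree such that

(1) $\mathcal{P}_{xy}=\sum_\nu w_\nu(x)F_{\nu y}$;

(2) if $w_\nu(x)\neq0$ and $z$ agrees on $S_\nu(x)$ with a zero of $\mathcal{P}_{xy}$, then $F_{\nu y}(z)=0$.
\end{claim}

\begin{proof}
Write $\mathcal{P}_{xy}(Z[u])=\sum_\nu w_\nu(x,u)h_\nu(y,Z)$ with nonnegative rational factors. For each $\nu$ and $x$, we split the set $\{u:w_\nu(x,u)>0\}$ as follows. While the remaining set has more than $2^{-3q}m^\kappa$ elements, choose a maximal set $S$ of positions on which at least a $(2/m)^{|S|}$ fraction of its elements agree. Remove these elements, and call them a \textit{part} with \textit{core} $S$. A part has at most $m^{\kappa-|S|}$ elements, so $|S|\leqslant3q$. By maximality, less than a $(2/m)^{|J|}$ fraction of a part can agree on a nonempty set $J$ disjoint from $S$. Over all $\nu$ and $x$, at most a $2^{-q}$ fraction of the pointers is \textit{left over} at the end.

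Call a table $Z$ \textit{rich} if, for every part and every configuration $z$, the part contains a pointer $u$ such that $Z[u]$ agrees with $z$ outside the core. For one part, one $z$, and a uniformly random table, Janson's inequality applies with
$$\Delta\leqslant\mu^2\bigl((1+2q/m)^\kappa-1\bigr)\leqslant4\kappa q\mu^2/m.$$
So the fraction of tables that are not rich is at most
$$2^{2q}m^\kappa q^\kappa\exp\bigl(-m/(8\kappa q)\bigr)\leqslant2^{-2q}.$$

Fix $y$. Let $V$ be the space of functions on rich tables spanned over $\Q$ by $1$ and the $h_\nu(y,\cdot)$. Call a pointer $u$ \textit{good} for $y$ if there are linear forms $\Lambda_z$ on $V$, indexed by $z\in\Sigma^\kappa$, such that
\begin{itemize}
\item $z\mapsto\Lambda_z(f)$ has low degree for every $f\in V$;
\item $\Lambda_z(1)=1$;
\item $\Lambda_z(f)=0$ if $f$ vanishes on all rich tables with $Z[u]=z$.
\end{itemize}
We show that almost all pointers are good. These conditions form a rational linear system, so we may work over $\C$. Identify $\Sigma$ with the $q$th roots of unity. For a monomial $z^\chi$ with exponents less than $q$, let $|\chi|$ be the number of its nonzero exponents. The functions of low degree are spanned by the monomials with $|\chi|\leqslant d$.

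Suppose that $u$ is not good. By linear duality, there are scalars $a_z$ with $\sum a_z\neq0$, and functions $f_z\in V$ vanishing when $Z[u]=z$, such that $z\mapsto f_z+a_z$ is orthogonal to all functions of low degree. Thus $f_z+a_z=\sum_{|\chi|>d}z^\chi g_\chi$ with $g_\chi\in V$. Evaluate this at a rich table $Z$ with $z=Z[u]$, and expand $z\mapsto a_z$ in monomials. Its constant term is nonzero, so after scaling we get
\begin{equation}\label{reduce}
1=\sum_{\chi\neq0}a'_\chi\,Z[u]^\chi+\sum_{|\chi|>d}Z[u]^\chi g_\chi(Z)\quad\text{on rich tables},
\end{equation}
for some scalars $a'_\chi$.

Consider monomials in the entries of $Z$ with exponents less than $q$. Call such a monomial \textit{reducible} if, for some $u$ that is not good, it has exponent $q-1$ at every position $(j,u_j)$. Multiplying it by $Z[u]^\chi$ and reducing the exponents modulo $q$ lowers its degree by at least $|\chi|$. By~\eqref{reduce}, a reducible monomial of degree at most $D$ is therefore a combination of monomials of smaller degree and an element of $V\cdot\mathrm{Pol}_{D-d-1}$. Here $\mathrm{Pol}_j$ is the span of the monomials of degree at most $j$.

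Fix a graded monomial order. Call a monomial \textit{standard} if, as a function on rich tables, it is not a combination of smaller ones. The standard monomials form a basis of the functions on rich tables, and their set is closed under taking divisors. By induction, $\mathrm{Pol}_D$ lies in the span of $V\cdot\mathrm{Pol}_{D-d-1}$ and the standard monomials of degree at most $D$ that are not reducible. So the number of reducible standard monomials of degree at most $D$ is at most $\rho+1$ times the number of all monomials of degree at most $D-d-1$.

Multiply this inequality by $\exp(-D/q)$ and sum over $D\geqslant0$. The result concerns a random monomial whose exponents are independent and take the value $j<q$ with probability proportional to $\exp(-j/q)$. It says that this monomial is standard and reducible with probability at most $(\rho+1)\exp(-3q)$.

These exponents are stochastically smaller than uniform ones. So the monomial is standard with probability at least $1-2^{-2q}$. Each exponent equals $q-1$ with probability at least $1/(3q)$. So, with probability at least $1-\kappa\exp(-m/(3q))\geqslant1-2^{-2q}$, each of the $\kappa$ rows of the table has a position with exponent $q-1$. Given this, pick such a position at random in each row. By symmetry we get a uniformly random pointer, and the monomial is reducible if this pointer is not good. Hence the fraction of pointers that are not good for $y$ is at most
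$$(2^q+1)\exp(-3q)+2\cdot2^{-2q}=o(2^{-q}).$$

We can therefore fix a pointer $u$ which is good for every $y$ and is never left over. Put $w_\nu(x)=w_\nu(x,u)$ and $F_{\nu y}(z)=\Lambda_z(h_\nu(y,\cdot))$, using the forms for $y$. If $w_\nu(x)\neq0$, let $S_\nu(x)$ be the core of the part containing $u$; otherwise let it be empty. The function $\sum_\nu w_\nu(x)h_\nu(y,\cdot)-\mathcal{P}_{xy}(z)$ vanishes when $Z[u]=z$, which proves (1).

For (2), let $z'$ be the zero in question, and let $Z$ be a rich table with $Z[u]=z$. The part containing $u$ has a pointer $u'$ with $Z[u']=z'$. The entry of $\mathcal{A}$ in row $(x,u')$ and column $(y,Z)$ is zero, and $w_\nu(x,u')>0$. By nonnegativity $h_\nu(y,Z)=0$, and hence $F_{\nu y}(z)=0$.
\end{proof}

It remains to recover a solution of~\eqref{sys} from these functions. We symmetrize them, as Minsky and Papert~\cite{MP} do, and differentiate.

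\begin{claim}\label{rational}
$\Rank_+(\mathcal{A},\Q)\geqslant2^{\ell/2}$.
\end{claim}

\begin{proof}
We may assume that Claim~\ref{lift} applies, since $q\geqslant\ell$. Let $L$ be the space of real vectors with coordinates $f^+_{it},f^-_{it},c_\tau$, where $t$ runs over the blocks, such that
$$\sum\nolimits_t(f^+_{it}-f^-_{it})=\sum\nolimits_\tau B_{\tau i}c_\tau\quad\text{for all }i.$$
Denote the corresponding unit vectors by $\be^+_{it},\be^-_{it},\be_\tau$. Let $L_{txy}\subset L$ be the subspace on which $f^\pm_{it'}=0$ for $t'\neq t$, and $c_\tau=0$ for all $\tau$ not active at $(x,y)$.

Call a point of $L$ \textit{admissible} if its coordinates are integers in $[0,N/3]$. Each of the spaces $L$ and $L_{txy}$ is spanned by those of the vectors
$$\be^+_{it}+\be^-_{it'},\qquad\be_\tau+\sum\nolimits_i\bigl(\max\{B_{\tau i},0\}\,\be^+_{it}+\max\{-B_{\tau i},0\}\,\be^-_{it}\bigr)$$
that it contains. A sum of at most $(q+2)d$ of these vectors is admissible. So a polynomial of degree at most $(q+2)d$ on either space is determined by its values at the admissible points of that space.

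An admissible point defines a random configuration as follows. Set the digits of $c_\tau$ random switches of each type $\tau$ to one. Choose $f^+_{it}$ and $f^-_{it}$ random ports in the $t$th blocks of the two sides of the $i$th pool; these will be loose. The two sides now have the same number $M_i$ of other live ports, and $M_i$ is an affine function of the point. Match these ports by a uniformly random bijection, and set all remaining digits to zero.

Consider an event of the form ``these $d$ switches and ports have these digits''. If it is consistent, it prescribes the status of at most $2d$ switches and permanent ports, and $j_i\leqslant d$ pairs of the $i$th bijection. Its probability is a polynomial of degree at most $2d$ in the point, divided by $\prod_iM_i(M_i-1)\cdots(M_i-j_i+1)$. Put $Q=\prod_iM_i(M_i-1)\cdots(M_i-d+1)$, and note that $Q(0)\neq0$. We conclude that the expectation of any function $F$ of low degree equals $\overline F/Q$ for a unique polynomial $\overline F$ of degree at most $(q+2)d$ on $L$.

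Let $\partial F$ be the differential of $\overline F/Q$ at the origin. It is a linear form on $L$, it depends linearly on $F$, and it is rational if $F$ is. The function $\mathcal{P}_{xy}$ is constant on the configurations arising from one admissible point, and its value is linear in the point. Thus
\begin{equation}\label{dP}
\partial\mathcal{P}_{xy}=C\sum\nolimits_{i,t}(f^+_{it}+f^-_{it})+\sum\nolimits_\tau\bigl(b_\tau+CI_\tau(x,y)\bigr)c_\tau.
\end{equation}

Since $|S_\nu(x)|<4q$, we can choose $t=t(\nu,x)$ so that no port in the $t$th block of any side has a digit in $S_\nu(x)$. We assert that
\begin{equation}\label{vanish}
\partial F_{\nu y}=0\ \text{ on }L_{txy}\quad\text{if }w_\nu(x)\neq0.
\end{equation}
Indeed, let $z$ arise from an admissible point of $L_{txy}$. For each $\tau$, turn on $c_\tau$ additional switches of type $-\tau$, avoiding those whose digit or whose ports' digits meet $S_\nu(x)$. This is possible because $N-N/3-3q\geqslant N/3$. By~\eqref{balance}, the two sides of every pool now have equally many loose ports, and we match them. No digit in $S_\nu(x)$ has changed, and the new configuration is a zero of $\mathcal{P}_{xy}$ by Claim~\ref{real}. So $F_{\nu y}(z)=0$ by Claim~\ref{lift}. Hence $\overline F_{\nu y}$ vanishes on $L_{txy}$, which proves~\eqref{vanish}.

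Now define rational matrices
$$G_i(x,y)=-C+\sum\nolimits_\nu w_\nu(x)\,\partial F_{\nu y}\bigl(\be^+_{i1}+\be^-_{i,t(\nu,x)}\bigr).$$
Splitting each summand according to the value of $t(\nu,x)$, we see that $\Rank G_i\leqslant4q\rho+1$. Let $\tau$ be active at $(x,y)$, and put $g=\be_\tau+\sum_iB_{\tau i}\be^+_{i1}\in L$. For every $t$, the vector $g-\sum_iB_{\tau i}(\be^+_{i1}+\be^-_{it})$ lies in $L_{txy}$. So~\eqref{vanish}, Claim~\ref{lift}(1) and~\eqref{dP} give
$$\sum_iB_{\tau i}\bigl(G_i(x,y)+C\bigr)=\sum_\nu w_\nu(x)\,\partial F_{\nu y}(g)=\partial\mathcal{P}_{xy}(g)=b_\tau+C\sum_iB_{\tau i}.$$
Thus $(G_i)$ is a rational solution of~\eqref{sys}. Claim~\ref{system} implies $4q\rho+1\geqslant2^{\ell-1}$, and so $\rho\geqslant2^{\ell/2}$ for large $\ell$.
\end{proof}

Theorem~\ref{main} follows from Claims~\ref{real} and~\ref{rational}, with $\ell$ the integer part of a sufficiently small fixed power of $r$.

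\end{document}
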